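# Packing and covering linear programs using variance reduction with importance sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a packing linear program and its dual covering program, given by a nonnegative $m\times n$ matrix with $N$ nonzero entries, to be solved to relative accuracy $\varepsilon$. We propose a primal–dual method that keeps old matrix–vector products in memory and corrects them with a few entries drawn by importance sampling. We prove that it converges exponentially, at a rate that does not depend on the width of the program. Its expected running time is $\tilde O(N+\sqrt{N(m+n)}/\varepsilon)$. Up to logarithms, this is never worse than the previous width-independent bounds $\tilde O(N/\varepsilon)$ and $\tilde O(N+(m+n)/\varepsilon^2)$, and it improves on the better of the two by a factor of up to $\sqrt{N/(m+n)}$. With exact products, the same method is a deterministic parallel algorithm with $\tilde O(1/\varepsilon)$ depth and $\tilde O(N/\varepsilon)$ work. The best depth known to us at nearly linear work was $\tilde O(1/\varepsilon^2)$.

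## 1. Introduction

This paper concerns the pair of dual linear programs

$$
\max\{\mathbf 1^\top x:\ Ax\le \mathbf 1,\ x\ge0\},\qquad \min\{\mathbf 1^\top y:\ A^\top y\ge \mathbf 1,\ y\ge 0\},\tag{1.1}
$$

where $A\in\mathbb R_{\ge0}^{m\times n}$ has $N$ nonzero entries and no zero row or column. Every packing or covering program with positive costs and right-hand sides takes this form after scaling rows and columns. Fractional set cover and fractional hypergraph matching are examples.

For $\varepsilon\in(0,1)$, an *$\varepsilon$-solution* is a feasible pair with $\mathbf 1^\top y\le(1+\varepsilon)\mathbf 1^\top x$. The *width* is the optimal value multiplied by $\max_{ij}A_{ij}$. It can be very large, and one looks for algorithms whose cost does not depend on it. The notation $\tilde O$ hides powers of $\ln(2N/\varepsilon)$.

Luby and Nisan [14] gave a width-independent algorithm with $\tilde O(\varepsilon^{-4})$ iterations, each consisting of products with $A$ and $A^\top$. The count was lowered to $\tilde O(\varepsilon^{-3})$ in [2] and to $\tilde O(\varepsilon^{-2})$ in [15]. Methods with $1/\varepsilon$ iterations exist, but they lose a polynomial factor in the dimension [4] or in the width [5].

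In the sequential setting there are two incomparable bounds. Koufogiannakis and Young [13] sample matrix entries and need time $\tilde O(N+(m+n)/\varepsilon^2)$. Accelerated coordinate descent needs time $\tilde O(N/\varepsilon)$ [3, 19].

For matrix games with additive error, Carmon, Jin, Sidford and Tian [6] combined sampling with a $1/\varepsilon$ rate by variance reduction. Applied to (1.1), their method takes time $\tilde O(N+\mathrm{width}\cdot\sqrt{N(m+n)}/\varepsilon)$. General results on monotone finite sums [1, 18, 20] likewise scale with a global Lipschitz constant.

These results leave two questions which, to our knowledge, have remained open. Can the width be removed from the variance-reduced bound? Can a width-independent parallel method converge in $\tilde O(1/\varepsilon)$ iterations? We answer both positively, in Corollaries 3.8 and 3.9.

Our starting point is the work of Martin and Nobile [16] on SAGA [9] for weighted sums $\sum_j\zeta_jf_j$. They use stored evaluations as a control variate and sample the correction from an auxiliary law $\tilde\zeta$. The weights then enter the step size only through the second moment $\sum_j\zeta_j^2/\tilde\zeta_j$, and the ratio $\zeta_{\max}/\zeta_{\min}$ drops out of the rate.

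We regard each coordinate of $Ax$ and $A^\top y$ as such a weighted sum, with the width in the role of that ratio. With a suitable sampling law, the second moment is governed by the *loads* $(Ax)_i$ and $(A^\top y)_j$ instead of the entries of $A$.

The main new step is to show that the relevant loads stay polylogarithmic without being constrained. Our multiplicative updates let $x$ grow only slowly, and we keep $y$ above an inverse-polynomial floor. A large row load would therefore have lasted long enough to make $y_i$ larger than it can be. In turn $y$ grows slowly, so a column with a large load has already been made negligible. A second, much deeper floor on $x$ lets us stop sampling such columns for a while, which bounds the work.

Several other components are borrowed. The iteration is the mirror-prox method [17] in the variance-reduced form of Alacaoglu and Malitsky [1], with the memory refreshed all at once as in [11]. Entropy regularization is used to obtain exponential convergence, as in [8]. Local norms for matrix games appear in [6, 7], threshold sampling from sorted lists is taken from [13], and floors on multiplicative weights appear in [10].

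Section 2 normalizes and regularizes the problem. Section 3 presents the method and analyzes its convergence and complexity. Section 4 discusses what remains open.

## 2. The regularized packing–covering problem

Operations and inequalities on vectors are coordinatewise. We count arithmetic operations, comparisons, evaluations of $\exp$ and $\ln$, and uniform random draws at unit cost.

### Normalization

**Assumption 2.1.** We have $\min_j\max_iA_{ij}=1$ and $\max_{ij}A_{ij}\le N/\varepsilon$, where $N$ is an upper bound for $m$, $n$ and the number of nonzero entries.

This is no restriction. Scale $A$ to obtain the first condition, and remove the columns that violate the second. Given an $\varepsilon$-solution of the reduced problem, extend $x$ by zeros. For each removed column, add $\varepsilon/N$ to $y$ at the row of its largest entry. The resulting pair is feasible. The cost of $y$ was at least $1$ and grows by at most $\varepsilon$, so we obtain a $3\varepsilon$-solution. Assumption 2.1 is in force from now on.

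### Parameters

Let $C_0$ be a large absolute constant, and set

$$
\lambda=\lceil C_0\ln(2N/\varepsilon)\rceil,\qquad K=200\lambda,\qquad G=2K^2,\qquad \rho=15G\lambda .
$$

The method has one free parameter, an integer $B$ with $K\le B\le K+N$. It determines

$$
\mu=\min\Big\{\frac1B,\frac{\varepsilon}{100\lambda}\Big\},\quad \tau=\frac1{200G^2B},\quad \ell=\frac{B}{10\tau},\quad S=\Big\lceil\frac{25\lambda}{\mu B}\Big\rceil,\quad T=S\ell .
$$

We write $\Pi$ for any quantity bounded by $c(\lambda N/\varepsilon)^c$, where $c$ is an absolute constant independent of $C_0$. Its value may change between occurrences. The parameters above and their inverses are of this kind. Only finitely many such bounds occur, so we fix $C_0$ large enough that each of them is at most $e^{\lambda/10}$.

### The regularized problem

For $z=(x,y)$ define

$$
F(z)=(A^\top y-\mathbf 1,\ \mathbf 1-Ax),\qquad \underline z=(e^{-B}\mathbf 1,\ e^{-\lambda}\mathbf 1),\qquad Z=\{z:\ z\ge\underline z\}.
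$$

The linear part of $F$ is skew-symmetric, so $\langle F(z)-F(w),z-w\rangle=0$ for all $z,w$. For scalars let

$$
D(a,b)=a\ln\frac ab-a+b,\qquad h(a,b)=\frac{(a-b)^2}{a+b}.
$$

For vectors, $D$ is summed over the coordinates. We shall use

$$
h(a,b)\le a+b,\qquad h(a,b)\le2(\sqrt a-\sqrt b)^2\le 2D(a,b),\qquad a\le 2\min\{a,b\}+6h(a,b).\tag{2.1}
$$

The bound by $D$ follows from $\ln t\le t-1$ at $t=\sqrt{b/a}$. The last inequality holds because $h(a,b)\ge a/6$ when $a>2b$.

**Lemma 2.2.** There exists $z^*=(x^*,y^*)\in Z$ such that

$$
\langle F(z^*)+\mu\ln z^*,\ z-z^*\rangle\ge0\qquad\forall z\in Z.\tag{2.2}
$$

Moreover $\|z^*\|_1\le 8N$ and $D(z^*,\underline z)\le\Pi$.

*Proof.* A continuous map $\Phi$ on a closed convex set admits a solution of the variational inequality if $\langle\Phi(z)-\Phi(z_0),z-z_0\rangle/\|z-z_0\|\to\infty$ as $\|z\|\to\infty$, for some $z_0$ in the set [12, Chapter I]. For $\Phi=F+\mu\ln$ and $z_0=\underline z$, the numerator is $\mu\langle\ln z-\ln\underline z,z-\underline z\rangle$, which grows superlinearly.

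Take $w=(e^{-B}\mathbf 1,2\cdot\mathbf 1)\in Z$. Assumption 2.1 gives $F(w)\ge\frac12\mathbf 1$, and $\langle F(w),w\rangle\le2m$. By convexity, $\langle\ln z^*,w-z^*\rangle\le D(w,\mathbf 1)-D(z^*,\mathbf 1)\le m+n$. Hence (2.2) at $w$ and skew-symmetry yield

$$
\tfrac12\|z^*\|_1\le\langle F(w),z^*\rangle\le 2m+\mu(m+n)\le4N .
$$

The bound on $D(z^*,\underline z)$ follows, since $\ln\underline z\ge-B\mathbf 1$. ∎

**Lemma 2.3.** If $z=(x,y)\in Z$ satisfies $D(z^*,z)\le e^{-\lambda/2}$, then $\big(x/\max_i(Ax)_i,\ y/\min_j(A^\top y)_j\big)$ is an $\varepsilon$-solution.

*Proof.* Let $\kappa=\mu\lambda\le\varepsilon/100$. Condition (2.2) says that $F(z^*)+\mu\ln z^*\ge0$, with equality in each coordinate that lies above its floor. Since $z^*\le e^\lambda\mathbf 1$, we get $Ax^*\le(1+\kappa)\mathbf 1$ and $A^\top y^*\ge(1-\kappa)\mathbf 1$.

By the equality case, $(Ax^*)_i\ge1-\kappa$ if $y_i^*>e^{-\lambda}$, and $(A^\top y^*)_j\le1+\kappa$ if $x_j^*>e^{-\lambda}$. Therefore

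$$
(1-\kappa)(\mathbf 1^\top y^*-me^{-\lambda})\le (y^*)^\top Ax^*\le(1+\kappa)\mathbf 1^\top x^*+\Pi e^{-\lambda}.
$$

By (2.1), $\|z-z^*\|_\infty\le\Pi e^{-\lambda/4}$. With $\eta=\varepsilon/50$ it follows that $Ax\le(1+\eta)\mathbf 1$ and $A^\top y\ge(1-\eta)\mathbf 1$. Some column has all its entries at most $1$, so $\mathbf 1^\top y\ge1/2$. The display then gives $(1-\eta)\mathbf 1^\top y\le(1+\eta)\mathbf 1^\top x$. The rescaled pair is feasible, and the ratio of its values is at most $\big(\frac{1+\eta}{1-\eta}\big)^2\le1+\varepsilon$. ∎

## 3. A variance-reduced method with importance sampling

We begin with the estimator of a single weighted sum. Here $u$ stands for the current point and $v$ for the stored one.

**Lemma 3.1.** Let $a_l,u_l>0$ and $v_l\ge0$, with $\sum_la_lv_l\le G$. Let $I_l$ be independent Bernoulli variables with means $\pi_l\ge\min\{1,\rho a_l(u_l+v_l)\}$. Set

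$$
X=\sum_l a_l(u_l-v_l)\frac{I_l}{\pi_l},\qquad s=\sum_la_l(u_l+v_l),\qquad\sigma=\sum_la_lh(u_l,v_l).
$$

Then $\mathbb EX=\sum_la_l(u_l-v_l)$ and $\mathbb EX^2\le(s+1)\sigma$. With probability at least $1-2e^{-5\lambda}$,

$$
|X-\mathbb EX|\le\tfrac12\sum_la_lu_l+1 .
$$

*Proof.* The terms with $\pi_l=1$ are deterministic. Every other term differs from its mean by at most $1/\rho$ and has variance at most $a_lh(u_l,v_l)/\rho$. Thus $\operatorname{Var}X\le\sigma/\rho\le s/\rho$. The Cauchy–Schwarz inequality gives $(\mathbb EX)^2\le s\sigma$, which proves the bound on the second moment.

By Bernstein's inequality, with the stated probability,

$$
|X-\mathbb EX|\le\sqrt{\frac{10s\lambda}{\rho}}+\frac{5\lambda}\rho\le\frac s{2G}+\frac{5G\lambda}{\rho}+\frac{5\lambda}{\rho}\le\frac12\sum_la_lu_l+\frac12+\frac13+\frac1{3G}.\qquad∎
$$

For $w>0$ let $\mathcal P(w,g)=\max\{\underline z,\,we^{-\tau g}\}$. This is the minimizer over $Z$ of $\tau\langle g,\cdot\rangle+D(\cdot,w)$. Put $p=\tau/B$ and $\nu=\tau\mu$.

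**The VR-IS algorithm.** Start from $z_0=\underline z$ and perform $S$ epochs of $\ell$ steps each.

At the beginning of an epoch, store the current iterate as $\phi=(\tilde x,\tilde y)$ and declare all columns *active*. Set $\chi_j=1$ if $(A^\top\tilde y)_j\le G$, and $\chi_j=0$ otherwise. Store

$$
r=A\tilde x,\qquad c_j=\chi_j(A^\top\tilde y)_j,\qquad M=(c-\mathbf 1,\ \mathbf 1-r).
$$

Step $k$ maps $z_k=(x_k,y_k)$ to $z_{k+1}$ as follows.

1. Compute $w_k=z_k^{1-p-\nu}\phi^{\,p}$ and the midpoint $z'=(x',y')=\mathcal P(w_k,M)$.

2. Draw independent uniform variables $\theta_j,\theta_i'\in[0,1]$. For the nonzero entries of $A$ let
$$
\pi_{ij}=\min\{1,\rho A_{ij}(x'_j+\tilde x_j)\},\qquad\pi'_{ij}=\min\{1,\rho A_{ij}(y'_i+\chi_j\tilde y_i)\}.
$$
For every row $i$ and every active column $j$ compute
$$
\hat r_i=r_i+\sum_{j:\,\theta_j\le\pi_{ij}}\frac{A_{ij}(x'_j-\tilde x_j)}{\pi_{ij}},\qquad 
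\hat c_j=c_j+\sum_{i:\,\theta'_i\le\pi'_{ij}}\frac{A_{ij}(y'_i-\chi_j\tilde y_i)}{\pi'_{ij}}.
$$
For the other columns set $\hat c_j=0$.

3. Set $\hat F=(\hat c-\mathbf 1,\mathbf 1-\hat r)$ and $z_{k+1}=\mathcal P(w_k,\hat F)$. Every column with $x_{k+1,j}=e^{-B}$ is *suspended*, that is, inactive, until the epoch ends.

The output is $z_T$, rescaled as in Lemma 2.3. The *exact variant* replaces all $\pi_{ij}$ and $\pi'_{ij}$ by $1$. Sections 3.1 and 3.2 cover both variants.

We write $\mathbb E_k$ and $\mathbb P_k$ for conditioning on the draws made before step $k$. These draws determine $z_k$, $\phi$, $z'$ and the active columns. Let $\mathcal E_k$ be the event that, at step $k$,

$$
|\hat r_i-(Ax')_i|\le\tfrac12(Ax')_i+1,\qquad|\hat c_j-(A^\top y')_j|\le\tfrac12(A^\top y')_j+1
$$

for all rows $i$ and all active columns $j$. Let $\Omega_k$ be the event that $\mathcal E_l$ holds for all $l<k$ and $z_l\le e^\lambda\mathbf 1$ for all $l\le k$. It is determined before step $k$.

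### 3.1. Control of the loads

The arguments in this subsection are pathwise.

**Lemma 3.2.** Suppose that $\Omega_k$ holds and that $Ax_l\le K\mathbf 1$ for all $l\le k$. Then $z_k/2\le z'\le2z_k$. If $\mathcal E_k$ holds as well, then $z_{k+1}\le2z'$ and

$$
x_{k+1}\le e^{5\tau}x_k,\qquad y_{k+1}\le e^{4K\tau}y_k,\tag{3.1}
$$

$$
\ln y_{k+1,i}\ge\ln y_{k,i}+\tau\big(\tfrac14(Ax_k)_i-5\big).\tag{3.2}
$$

If, in addition, column $j$ is active and $x_{k+1,j}>e^{-B}$, then

$$
\ln x_{k+1,j}\le\ln x_{k,j}-\tau\big(\tfrac14(A^\top y_k)_j-5\big).\tag{3.3}
$$

*Proof.* The coordinates of $\ln z_k$ and $\ln\phi$ lie in $[-B,B]$. Hence $\|\ln w_k-\ln z_k\|_\infty\le\nu B+2pB\le3\tau$. We also have $\|M\|_\infty\le G+1$ and $z_k\in Z$. Therefore $\|\ln z'-\ln z_k\|_\infty\le\tau(G+4)\le1/100$, which proves the first claim.

On $\mathcal E_k$ it follows that

$$
\tfrac14(Ax_k)_i-1\le\hat r_i\le3K+1,\qquad \hat c_j\ge\tfrac14(A^\top y_k)_j-1\quad(j\text{ active}).
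$$

In particular $\hat c_j\ge-1$ for every $j$. Substituting these bounds in step 3 gives (3.1)–(3.3). Finally $4K\tau\le1/100$, so $z_{k+1}\le e^{1/50}z'$. ∎

**Lemma 3.3.** On $\Omega_k$ the following hold.

(i) $Ax_k\le K\mathbf 1$.

(ii) If column $j$ is suspended during step $k$, then $x_{k,j}\le e^{-B/2}$.

(iii) If $(A^\top y_k)_j>G$, then $x_{k,j}\le e^{-5\lambda}$.

*Proof.* We argue by induction on $k$, so Lemma 3.2 applies to all steps $l<k$. Let $W=1/(8\tau)$ and $W'=W/K$, both integers. By (3.1), $x$ grows by a factor of at most $2$ in $W$ steps, and so does $y$ in $W'$ steps. If $k\le W$, then $x_k\le2e^{-B}\mathbf 1$, and (i) and (iii) are immediate. For these two claims we may thus assume $k>W$.

(i) Suppose $(Ax_k)_i>K$. Then $(Ax_l)_i\ge K/2$ for $k-W\le l<k$. Summing (3.2) over these steps gives

$$
\ln y_{k,i}-\ln y_{k-W,i}\ge\tfrac18\big(K/8-5\big)>2\lambda .
$$

This is impossible, because both logarithms lie in $[-\lambda,\lambda]$.

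(ii) The coordinate was equal to $e^{-B}$ at most $\ell$ steps earlier. By (3.1) it has since grown by a factor of at most $e^{5\tau\ell}=e^{B/2}$.

(iii) We have $(A^\top y_l)_j\ge G/2$ for $k-W'\le l<k$. Suppose that at one of these steps the column is suspended or reaches its floor. Then $x_{k,j}\le2e^{-B/2}\le e^{-5\lambda}$. Otherwise (3.3) applies at all of these steps, and

$$
\ln x_{k,j}\le\lambda-\frac{G/8-5}{8K}=\lambda-\frac K{32}+\frac5{8K}\le-5\lambda .\qquad∎
$$

The stored point $\phi$ is an earlier iterate, so it also satisfies (i) and (iii). On $\Omega_k$, Lemma 3.1 therefore applies to $\hat r_i-r_i$ with $(u,v)=(x',\tilde x)$. It also applies to $\hat c_j-c_j$ for active $j$, with $(u,v)=(y',\chi_j\tilde y)$. Hence

$$
\mathbb E_k\hat r=Ax',\qquad\mathbb E_k\hat c_j=(A^\top y')_j\quad(j\text{ active}),\qquad\mathbb P_k(\mathcal E_k^c)\le4Ne^{-5\lambda}.\tag{3.4}
$$

Each sampled term is at most $1/\rho$ in absolute value unless its probability is $1$. So for every outcome of the draws we also have

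$$
\|\hat F\|_\infty+\|F(z')\|_\infty+\|z'\|_\infty\le\Pi e^\lambda.\tag{3.5}
$$

### 3.2. Convergence analysis of the VR-IS algorithm

Let $\xi=\hat F-M$ be the correction at step $k$. The next lemma bounds its second moment by the distance to the memory, with a constant free of the width. It plays the role of the bound on $\sum_j\zeta_j^2/\tilde\zeta_j$ in [16].

**Lemma 3.4.** On $\Omega_k$, with the sum taken over all $n+m$ coordinates,

$$
\mathbb E_k\sum_l z'_l\,\xi_l^2\le62G^2D(z',\phi)+\Pi e^{-3\lambda}.
$$

*Proof.* Put $h^x_j=h(x'_j,\tilde x_j)$ and $h^y_i=h(y'_i,\tilde y_i)$. By (2.1), $H:=\|h^x\|_1+\|h^y\|_1\le2D(z',\phi)$. Lemmas 3.2 and 3.3 give $Ax'\le2K\mathbf 1$ and $A\tilde x\le K\mathbf 1$, so $Ah^x\le3K\mathbf 1$.

*Rows.* Lemma 3.1 gives $\mathbb E_k(\hat r_i-r_i)^2\le4K(Ah^x)_i$. Apply the last inequality in (2.1) to $y_i'$ and exchange the sums:

$$
\sum_iy'_i(Ah^x)_i\le18K\|h^y\|_1+2\sum_jh^x_j\min\{(A^\top y')_j,(A^\top\tilde y)_j\}.
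$$

If the minimum exceeds $2G$, then Lemma 3.3(iii) applies both to $z_k$ and to $\phi$. In that case $h^x_j\le3e^{-5\lambda}$, and the term is at most $\Pi e^{-4\lambda}$. The right-hand side is thus at most $4GH+\Pi e^{-4\lambda}$. The rows contribute at most $16KGH+\Pi e^{-4\lambda}$.

*Columns.* Suppose first that $j$ is suspended or that $(A^\top y_k)_j>G$. Then $x'_j\le2e^{-5\lambda}$ by Lemma 3.3. By (3.5), such columns contribute at most $\Pi e^{-3\lambda}$.

Every remaining column is active and has $(A^\top y')_j\le2G$. If $\chi_j=1$, Lemma 3.1 gives $\mathbb E_k(\hat c_j-c_j)^2\le4G(A^\top h^y)_j$. These columns contribute at most

$$
4G\sum_ih^y_i(Ax')_i\le8KGH .
$$

If $\chi_j=0$, Lemma 3.1 with $v=0$ gives $\mathbb E_k(\hat c_j-c_j)^2\le5G^2$. Moreover $\tilde x_j\le e^{-5\lambda}$ by Lemma 3.3(iii), so $x'_j\le2e^{-5\lambda}+6h^x_j$ by (2.1). These columns contribute at most $30G^2H+\Pi e^{-5\lambda}$.

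Since $24K\le G$, the total is at most $31G^2H+\Pi e^{-3\lambda}$. ∎

**Lemma 3.5.** On $\Omega_k$,

$$
\mathbb E_k\big[D(z^*,z_{k+1})\mathbb 1_{\mathcal E_k}\big]\le(1-p-\nu)D(z^*,z_k)+pD(z^*,\phi)+\Pi e^{-3\lambda}.
$$

*Proof.* For $v=\mathcal P(w,g)$ and $u\in Z$, the optimality of $v$ gives

$$
\tau\langle g,v-u\rangle\le\langle\ln v-\ln w,u-v\rangle=D(u,w)-D(u,v)-D(v,w).
$$

Use this with $w=w_k$, first for $(g,v,u)=(\hat F,z_{k+1},z^*)$ and then for $(g,v,u)=(M,z',z_{k+1})$. Adding the two inequalities and dropping $-D(z_{k+1},z')$, we obtain

$$
D(z^*,z_{k+1})\le D(z^*,w_k)-D(z',w_k)-\tau\langle\hat F,z'-z^*\rangle+\tau\langle\xi,z'-z_{k+1}\rangle .
$$

The difference $D(z^*,w)-D(z',w)$ is affine in $\ln w$. The vector $\ln w_k$ is the convex combination of $\ln z_k$, $\ln\phi$ and $\ln\mathbf 1$ with weights $1-p-\nu$, $p$ and $\nu$. For the last of the three resulting terms, convexity, (2.2) and skew-symmetry give

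$$
\nu\big(D(z^*,\mathbf 1)-D(z',\mathbf 1)\big)\le\nu\langle\ln z^*,z^*-z'\rangle\le\tau\langle F(z^*),z'-z^*\rangle=\tau\langle F(z'),z'-z^*\rangle .
$$

Consequently

$$
\begin{aligned}
D(z^*,z_{k+1})\le{}&(1-p-\nu)D(z^*,z_k)+pD(z^*,\phi)-pD(z',\phi)\\
&+\tau\underbrace{\langle F(z')-\hat F,z'-z^*\rangle}_{=:R_1}+\tau\underbrace{\langle\xi,z'-z_{k+1}\rangle}_{=:R_2}.
\end{aligned}\tag{3.6}
$$

By (3.4), only suspended columns contribute to $\mathbb E_kR_1$. Each of them contributes

$$
(A^\top y')_j(x'_j-x^*_j)\le(A^\top y')_j\,x'_j\le\Pi e^{-4\lambda},
$$

by Lemma 3.3(ii). By (3.5) we have $|R_1|\le\Pi e^{2\lambda}$. Together with the probability bound in (3.4), this gives $\mathbb E_k[R_1\mathbb 1_{\mathcal E_k}]\le\Pi e^{-3\lambda}$.

Next, $|\ln z'-\ln z_{k+1}|\le\tau|\xi|$ coordinatewise, and $z_{k+1}\le2z'$ on $\mathcal E_k$. On this event, therefore, $|z'-z_{k+1}|\le2\tau z'|\xi|$. Lemma 3.4 and the identity $\tau^2G^2=p/200$ yield

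$$
\tau\,\mathbb E_k[R_2\mathbb 1_{\mathcal E_k}]\le\tfrac{124}{200}\,pD(z',\phi)+\Pi e^{-3\lambda}.
$$

Multiply (3.6) by $\mathbb 1_{\mathcal E_k}$ and take expectations. Since $\mathbb P_k(\mathcal E_k)\ge3/4$, the term $-pD(z',\phi)$ absorbs the contribution of $R_2$. ∎

We can now state the convergence result.

**Theorem 3.6.** For every integer $B$ with $K\le B\le K+N$, with probability at least $9/10$ the event $\Omega_T$ holds and the VR-IS algorithm returns an $\varepsilon$-solution.

*Proof.* Let $\delta=\Pi e^{-3\lambda}$ be the error term in Lemma 3.5, and define

$$
d_k=\mathbb E[D(z^*,z_k)\mathbb 1_{\Omega_k}],\qquad \bar d_{k+1}=\mathbb E[D(z^*,z_{k+1})\mathbb 1_{\Omega_k\cap\mathcal E_k}].
$$

The events $\Omega_k$ decrease with $k$. If step $k$ belongs to the epoch that starts at $k_0$, Lemma 3.5 therefore gives

$$
d_{k+1}\le\bar d_{k+1}\le(1-p-\nu)d_k+pd_{k_0}+\delta.\tag{3.7}
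$$

By induction and Lemma 2.2, $\bar d_k\le d_0+k\delta\le\Pi$ for $1\le k\le T$.

If a coordinate of $z_{k+1}$ exceeds $e^\lambda$, then $D(z^*,z_{k+1})\ge e^\lambda/4$ by (2.1) and Lemma 2.2. The event $\Omega_0$ is certain. Markov's inequality and (3.4) thus imply

$$
\mathbb P(\Omega_T^c)\le\sum_{k<T}\big(4Ne^{-5\lambda}+4e^{-\lambda}\bar d_{k+1}\big)\le\Pi e^{-\lambda}.
$$

Now iterate (3.7) over one epoch. With $q=p+\nu\in[p,2p]$ and $p\ell=1/10$,

$$
d_{k_0+\ell}\le\Big(1-\frac\nu q\big(1-(1-q)^\ell\big)\Big)d_{k_0}+\ell\delta\le\Big(1-\frac{\mu B}{25}\Big)d_{k_0}+\ell\delta .
$$

After $S$ epochs, $d_T\le e^{-\lambda}d_0+T\delta\le\Pi e^{-\lambda}$. Outside an event of probability at most $\Pi e^{-\lambda/2}\le1/10$, we therefore have both $\Omega_T$ and $D(z^*,z_T)\le e^{-\lambda/2}$. Lemma 2.3 completes the proof. ∎

### 3.3. Complexity analysis of the VR-IS algorithm

We sort the entries of every row and every column once, in decreasing order. At the start of an epoch, each row is split into two sorted linked lists according to the value of $\chi_j$. When column $j$ is suspended, its $N_j$ entries are removed from these lists.

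The entries selected in step 2 form a prefix of each list. A step therefore costs $O(m+n)$ plus a constant per selected entry. Refreshing the memory and handling the suspensions costs $O(N)$ per epoch.

**Lemma 3.7.** In each epoch, the expected number of entries selected in the steps $k$ at which $\Omega_k$ holds is at most $N+2\rho G\ell(m+n)$.

*Proof.* It suffices to bound, along every path, the sum of the conditional expectations of these numbers. The estimates $\hat r_i$ account for $\sum_{ij}\pi_{ij}\le3\rho Km$ per step. An active column $j$ accounts for

$$
\sum_i\pi'_{ij}\le\min\big\{N_j,\ \rho\,(2(A^\top y_k)_j+G)\big\}.
$$

Fix $j$. The steps of the epoch at which $\Omega_k$ holds and $j$ is active form an initial segment $k_0,\dots,k_1$, which we may assume nonempty. We charge $N_j$ to step $k_1$. At each earlier step, $\mathcal E_k$ holds and the column does not reach its floor, so (3.3) applies. Summing it gives

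$$
\tau\sum_{k=k_0}^{k_1-1}\big(\tfrac14(A^\top y_k)_j-5\big)\le\ln x_{k_0,j}-\ln x_{k_1,j}\le2B .
$$

Hence $\sum_{k=k_0}^{k_1-1}(A^\top y_k)_j\le20\ell+8B/\tau=100\ell$. Column $j$ accounts for at most $N_j+\rho\ell(200+G)$ in total. Summing over $j$ and adding the row estimates proves the claim. ∎

**Corollary 3.8.** There is a randomized algorithm that always returns an $\varepsilon$-solution of (1.1) and has expected running time

$$
\tilde O\Big(N+\frac{\sqrt{N(m+n)}}{\varepsilon}\Big).
$$

*Proof.* We have $S=\tilde O(1+1/(\varepsilon B))$ and $\rho G\ell=\tilde O(B^2)$. By Lemma 3.7, the expected cost incurred while $\Omega_k$ holds is

$$
\tilde O\Big(\Big(1+\frac1{\varepsilon B}\Big)\big(N+B^2(m+n)\big)\Big).
$$

For $B=K+\lceil\sqrt{N/(m+n)}\rceil$ this is the stated bound.

Stop the run if its cost exceeds ten times this bound. By Theorem 3.6 and Markov's inequality, the run finishes with an $\varepsilon$-solution with probability at least $4/5$. Whether a pair is an $\varepsilon$-solution can be checked in time $O(N)$, so we repeat until the check succeeds. ∎

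**Corollary 3.9.** There is a deterministic algorithm that computes an $\varepsilon$-solution of (1.1) in $O(\varepsilon^{-1}\ln^7(2N/\varepsilon))$ iterations. Each iteration consists of $O(1)$ products with $A$ and $A^\top$ and coordinatewise operations. The algorithm has depth $\tilde O(1/\varepsilon)$ and work $\tilde O(N/\varepsilon)$.

*Proof.* Run the exact variant with $B=K$. Its iterates are not random, so the event of Theorem 3.6, having positive probability, is certain. Here $S=O(\lambda/\varepsilon)$ and $\ell=O(\lambda^6)$. Each step takes work $O(N)$ and depth $O(\ln 2N)$. ∎

Table 1 compares these bounds with the earlier ones.

| Method | Work | Parallel depth |
|---|---|---|
| Entry sampling [13] | $N+(m+n)/\varepsilon^2$ | – |
| Coordinate descent [3, 19] | $N/\varepsilon$ | – |
| Parallel method [15] | $N/\varepsilon^2$ | $1/\varepsilon^2$ |
| Variance reduction for games [6] | $N+\mathrm{width}\cdot\sqrt{N(m+n)}/\varepsilon$ | – |
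| VR-IS | $N+\sqrt{N(m+n)}/\varepsilon$ | – |
| VR-IS, exact variant | $N/\varepsilon$ | $1/\varepsilon$ |

*Table 1. Cost of solving (1.1) to relative accuracy $\varepsilon$, up to logarithmic factors. A dash marks a method stated as a sequential algorithm.*

**Remark 3.10 (size of the gain).** The term $\sqrt{N(m+n)}/\varepsilon$ is the geometric mean of $N$ and $(m+n)/\varepsilon^2$, and it is $O(N/\varepsilon)$. Corollary 3.8 is therefore never worse than the first two rows of Table 1, up to logarithms. At $\varepsilon=(m+n)/N$ it improves on both by a factor of order $\sqrt{N/(m+n)}$. For example, if $m=n$, $N=n^{5/4}$ and $\varepsilon=n^{-1/4}$, the exponent of $n$ drops from $3/2$ to $11/8$.

**Remark 3.11 (matrix games).** Adding $2$ to all entries of a game with payoffs in $[-1,1]$ produces a dense instance of (1.1). An $\varepsilon$-solution of that instance gives an $O(\varepsilon)$-equilibrium. For dense matrices, Corollary 3.8 thus contains the bound of [6] for games on two simplices, and any polynomial improvement of it would improve that bound as well.

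## 4. Conclusions

We have shown that stored products, corrected by importance sampling, solve packing and covering programs in time $\tilde O(N+\sqrt{N(m+n)}/\varepsilon)$ regardless of the width. The analysis rests on the fact that the iteration itself keeps the relevant loads polylogarithmic. The same fact gives a deterministic parallel method with $\tilde O(1/\varepsilon)$ iterations.

The results are asymptotic. The constants and the powers of the logarithm are large, and we have not optimized them or tested the method numerically. We prove no lower bound. The argument also does not cover mixed packing–covering systems. There the constant objective vector is replaced by one that depends on a second family of dual variables, and the growth bound (3.1) for $x$ no longer follows. Whether the same complexities hold in that setting is left open.
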